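\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}

\begin{document}
\title{Continuity of the phase transition of the 2D continuum $\varphi^4$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spontaneous magnetization of the continuum $\varphi^4_2$ model vanishes at the critical point, for every value of the coupling constant. The proof uses the excursion decomposition of the Gaussian free field as an FK representation that survives the removal of the lattice cutoff. The outer boundary of an excursion cluster imposes a constant boundary value on the field inside it, and we show that every positive constant selects the plus phase, uniformly in the shape of the boundary. Together with crossing estimates for the clusters, this implies that the ordered phase is open.
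\end{abstract}

\maketitle

\section{Introduction}

The $\varphi^4_2$ model is the simplest interacting Euclidean field theory with a phase transition (see \cite{Simon,GJ} for background). Glimm, Jaffe and Spencer \cite{GJS} proved that its spin-flip symmetry is broken when the mass parameter is very negative. In the other direction, it was shown in \cite{GJ74,Baker,MR} that the mass gap closes continuously as this parameter is lowered from large positive values. These results allow the magnetization to jump at the transition, and to our knowledge it has remained open whether it does.

In this note we rule out such a jump. Our main tool is the excursion decomposition of Aru, Lupu and Sep\'ulveda \cite{ALS}, which writes the Gaussian free field (GFF) as a sum of positive measures on disjoint clusters, with independent signs. The $\varphi^4$ interaction does not see these signs. The decomposition therefore gives an FK representation of the continuum model, and we study its percolation.

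Fix a coupling constant $\lambda>0$. Call a bounded Jordan domain $O$ \emph{admissible} if $\partial O$ has upper Minkowski dimension less than $2$, and write $\Lambda_n=(-n,n)^2$. Let $\Phi^O$ be the zero boundary GFF in $O$, with action $\frac12\int|\nabla\varphi|^2$. For $\mu\in\R$ and $b,h\ge0$, denote by $\av{\cdot}_{O,b,h}$ the law of $\Phi=b+\Phi^O$ reweighted by
$$\exp\big(-U_O+h\Phi(O)\big),\qquad U_O=\int_O\frac\lambda4:\!\Phi^4\!:+\frac\mu2:\!\Phi^2\!:.$$
Here $\Phi(A)$ stands for $\Phi(\1_A)$, and Wick ordering is always with respect to the whole-plane covariance $(1-\Delta)^{-1}$. We omit $h$ when it is zero. A \emph{density} is a non-negative, compactly supported, Riemann integrable function with integral $1$. For any density $f$ set
$$M(\mu,h)=\lim_{N\to\infty}\av{\Phi(f)}_{\Lambda_N,0,h},\qquad m^*(\mu)=\lim_{h\downarrow0}M(\mu,h).$$
The spontaneous magnetization $m^*$ is non-increasing in $\mu$, and $\mu_c=\sup\{\mu:m^*(\mu)>0\}$ is finite \cite{GJS,GJ}.

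We prove three theorems. The first is the main result, and the other two are the steps that lead to it.

\begin{thm}[Continuity of the phase transition]\label{thm:main}
For every $\lambda>0$ we have $m^*(\mu_c)=0$, and $m^*(\mu)\to0$ as $\mu\uparrow\mu_c$.
\end{thm}

The second theorem holds at every $\mu$, including $\mu_c$.

\begin{thm}[Constant boundary values select the plus phase]\label{thm:bc}
For every $\mu\in\R$ and $b>0$,
$$\lim_{R\to\infty}\ \sup\big|\av{\Phi(f)}_{O,b}-m^*(\mu)\big|=0,$$
where the supremum is over admissible domains $O$ and densities $f$ with $\dist(\supp f,O^c)\ge R$.
\end{thm}

The third says that order is already visible with zero boundary values, and that it is stable. Write $v_\mu(N)=\av{\Phi(\Lambda_N)^2}_{\Lambda_N,0}$.

\begin{thm}[Stability of long-range order]\label{thm:order}
If $m^*(\mu)>0$, then $\liminf_N v_{\mu'}(N)/N^4>0$ for all $\mu'$ in a neighbourhood of $\mu$. Conversely, if $\limsup_N v_\mu(N)/N^4>0$, then $m^*(\mu)>0$.
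\end{thm}

Some remarks on earlier work and on the proof are in order.
\begin{enumerate}[i.]
\item On the lattice, continuity is known for the Ising model \cite{Yang,ADS}, for planar Potts models with $q\le4$ \cite{DST}, and for the $\varphi^4$ model in dimension at least $3$ \cite{GPPS1}. Sharpness for lattice $\varphi^4$ goes back to \cite{ABF}, and there is much recent work on sharpness for real-valued spins \cite{GPPS2,PV,GKPPS,EHL}. The continuity proofs do not carry over to our setting. There is no exact solution or self-duality, and the infrared bound used in \cite{ADS,GPPS1} is not integrable in two dimensions. Moreover, all estimates have to be uniform in the mesh size.
\item We use \cite{ALS} in two ways. The independence of the signs turns moments of the field into moments of cluster masses, as in the proof of convergence given there. This produces macroscopic clusters. The height gap along the outer boundary of a cluster then replaces the wired boundary condition of the Ising model.
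\item For bounded spins, an open circuit imposes the largest possible boundary condition. Here it only imposes the value $\sqrt{\pi/2}$, on a fractal curve, and Theorem \ref{thm:bc} is what makes this sufficient. That theorem fails for the massless GFF, so the interaction has to enter its proof.
\item Several other ideas are borrowed. Surrounding a decreasing event by a circuit at bounded cost comes from \cite{DST,DT}, and gluing arms found by the square-root trick is in the spirit of \cite{DSTslab}. Replacing a spin by its mean using the GHS inequality is the mechanism behind mean-field bounds \cite{TH}. Weak boundary fields were treated by analyticity in \cite{MMP}; see \cite{GPPS2} for weak boundary fields in lattice $\varphi^4$. Lemma \ref{lem:linear} adapts the method of \cite{BFS2}.
\end{enumerate}

Section \ref{s:prelim} collects the known results that we use. Theorem \ref{thm:bc} is proved in Section \ref{s:bc}, and Theorems \ref{thm:order} and \ref{thm:main} in Section \ref{s:perco}. Section \ref{s:further} discusses what remains open.

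\section{Definitions and preliminaries}\label{s:prelim}

Distances are measured in the supremum norm, and $\Lambda_n(z)=z+\Lambda_n$. Unless stated otherwise, constants $c,C$ depend only on $\lambda$ and $\mu$.

Let $a=2^{-J}$ be the mesh size, $\Delta$ the graph Laplacian of $a\Z^2$, and
$$c_a=(a^2-\Delta)^{-1}(0,0)=\tfrac1{2\pi}\log\tfrac1a+O(1),\qquad V(s)=\tfrac\lambda4(s^4-6c_as^2)+\tfrac\mu2s^2.$$
A \emph{system} consists of a finite set $W\subset a\Z^2$, masses $\kappa:W\to[0,\infty)$ and a field $H:W\to[0,\infty)$. Its law is proportional to
$$\exp\Big(-\frac12\sum_{\{x,y\}:\,x\sim y}(\varphi_x-\varphi_y)^2-\sum_{x\in W}\big(a^2V(\varphi_x)+\tfrac12\kappa_x\varphi_x^2-H_x\varphi_x\big)\Big)\prod_{x\in W}d\varphi_x,$$
with $\varphi=0$ outside $W$. We write $m_x=\av{\varphi_x}$. We let $S(x,y)$ be the two-point function at $H=0$, and $SF(x)=\sum_yS(x,y)F_y$. If $e_x$ is the number of neighbours of $x$ outside $W$, then imposing the boundary value $b$ amounts to adding $be$ to $H$.

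The following properties are classical.
\begin{enumerate}[(C1)]
\item (Griffiths \cite{GRS1}.) Moments are non-negative, increase with $W$ and $H$, and decrease with $\kappa$ and $\mu$. In particular $\av{\varphi_x;\varphi_y}\ge0$.
\item (GHS \cite{SG}.) Third cumulants are non-positive. Hence $m$ is concave along non-negative directions in $H$, and
$$m(H+H')\le m(H)+SH',\qquad \av{\varphi_z;\varphi_x^2}\le2m_x\av{\varphi_z;\varphi_x}.$$
\item (Lebowitz and tree inequalities \cite{BFS1}.) For $H=0$, the fourth cumulant satisfies
$$-6\lambda a^2\sum_w\prod_{i=1}^4S(x_i,w)\le u_4(x_1,x_2,x_3,x_4)\le0.$$
\item (Lee--Yang \cite{SG}.) For $H=be$, the map $b\mapsto m_x$ extends to a holomorphic function on $\{\Re b>0\}$ with non-negative real part.
\item (Weak coupling \cite{BFS2}.) If $\theta$ is large enough and then $a$ is small enough, every system with $\kappa\ge a^2\theta$ satisfies $S(z,z)\le c_a$ and $a^2\sum_wS(z,w)^p\le1$ for $p=2,3$.
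\end{enumerate}
The result of \cite{BFS2} behind (C5) concerns the infinite-volume model with bare mass $m_0$, Wick ordered at that mass. It states that for $\lambda/m_0^2$ small, and in units where $m_0=1$, the two-point function is close to the free one in $L^1\cap L^\infty$, uniformly in the mesh. The mass parameter $\mu+\theta$ corresponds to $m_0^2+\frac{3\lambda}{4\pi}\log m_0^2=\mu+\theta+o(1)$, so (C5) follows from (C1).

\subsection{The continuum limit}

For admissible $O$, let $O_a$ be the set of $x\in a\Z^2$ with $x+[-a/2,a/2]^2\subset O$. Its complement in $a\Z^2$ is unbounded, and is connected when diagonal steps are allowed. Put $\Phi_a(f)=a^2\sum_xf(x)\varphi_x$.

We use the standard lattice approximation theorem \cite{GRS1,Simon}. Under the discrete GFF in $O_a$ with boundary value $b$, the field and the Wick-ordered interaction $U_a$ converge jointly in law to $(\Phi,U_O)$. For all $\lambda>0$ and $\mu\in\R$, the expectation of $e^{-U_a}$ stays bounded. Thus the system on $O_a$ with $\kappa=0$ and $H=be+a^2h$ converges, with its moments, to $\av{\cdot}_{O,b,h}$. The domain enters this theorem through the convergence of Green's functions and the integrability of all powers of $\log\dist(\cdot,\partial O)$, and both hold for admissible domains. We also use that the pressure
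$$p(\mu,h)=\lim_{N\to\infty}|\Lambda_N|^{-1}\log\E\big[e^{-U_{\Lambda_N}+h\Phi(\Lambda_N)}\big]$$
exists and is finite \cite{GRS2}, where $\E$ refers to the zero boundary GFF.

\begin{lemma}\label{lem:thermo}
The following hold.
\begin{enumerate}
\item For every density $f$, $\av{\Phi(f)}_{O,0,h}\le M(\mu,h)$. Moreover, the system on $O_a$ with $\kappa=0$ and $H=a^2h$ satisfies $\limsup_{a\to0}\max_xm_x\le M(\mu,h)$.
\item $M(\mu,h)=o(h)$ as $h\to\infty$.
\item $m^*$ is upper semicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C1), $\av{\Phi(f)}_{O,0,h}$ increases with $O$. Its limit is linear and translation invariant in $f$, which justifies the definition of $M$ and gives the first bound. For the second, take $N$ so large that $O\subset\Lambda_N(x-y)$ for all $x\in O$ and $y\in\Lambda_1$. Then $m_x$ is at most the magnetization at $y$ in $\Lambda_N$, for each lattice point $y\in\Lambda_1$. Average over $y$ and let $a\to0$.

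Monotonicity also gives $\av{\Phi(\Lambda_N)}_{\Lambda_N,0,h}/|\Lambda_N|\to M(\mu,h)$, so $p(\mu,h)-p(\mu,0)=\int_0^hM(\mu,h')dh'$. For $s>0$ and $\Lambda=\Lambda_N$, Cauchy--Schwarz gives
$$\E\big[e^{-U_\Lambda+h\Phi(\Lambda)}\big]^2\le\E\big[e^{-2U_\Lambda+s\int:\Phi^2:}\big]\,\E\big[e^{-s\int:\Phi^2:+2h\Phi(\Lambda)}\big]\le e^{(C_s+h^2/s)|\Lambda|},$$
since the last expectation is Gaussian. Hence $p(\mu,h)=o(h^2)$, and (2) follows because $M$ increases with $h$. Finally, $m^*(\mu)=\inf_{h>0}(p(\mu,h)-p(\mu,0))/h$, and $p$ is convex and thus continuous in $\mu$.
\end{proof}

\subsection{FK representation and excursion decomposition}

Consider the system on $W$ with $\kappa=H=0$. Given $\varphi$, open each edge $xy$ independently with probability $1-\exp(-2(\varphi_x\varphi_y)_+)$, and call the resulting configuration $\omega$. Its clusters are the sign clusters of the metric graph extension of $\varphi$ \cite{Lupu}. Given $|\varphi|$, it is the FK representation of the Ising model with couplings $|\varphi_x\varphi_y|$ \cite{LW}. Write $\P_W$ for the law of $(|\varphi|,\omega)$, and let $\nu_k^a(A)$ be the sum of $a^2|\varphi_x|$ over the vertices in $A$ of the $k$-th cluster.

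Given $(|\varphi|,\omega)$, the signs of the clusters are independent and uniform. Together with Jensen's inequality and (C3), this gives
\begin{equation}\label{eq:moments}
\av{\Phi_a(A)\Phi_a(A')}=\E_W\sum_k\nu^a_k(A)\nu^a_k(A'),\qquad \E_W\Big[\Big(\sum_k\nu^a_k(A)^2\Big)^2\Big]\le3\av{\Phi_a(A)^2}^2.
\end{equation}
Griffiths' inequality for the Ising model shows that the density of $|\varphi|$ is log-supermodular. Combined with the monotonicity of the FK measure, this gives the following properties; see \cite{LO,GPPS2}.
\begin{enumerate}[(F1)]
\item $\P_W$ is positively associated.
\item Let $W'\subset W$. Conditionally on $|\varphi|$ outside $W'$ and on the edges with no endpoint in $W'$, the configuration in $W'$ dominates $\P_{W'}$. In particular $\P_W$ increases with $W$.
\end{enumerate}
We will also need the general RSW theorem. Let $\mathcal C(m,n)$ be the event that $[-m,m]\times[-n,n]$ is crossed horizontally.

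\begin{thm}[{\cite[Theorem 1]{KST}}]\label{thm:KST}
There is an increasing homeomorphism $\psi$ of $[0,1]$ with the following property. For every positively associated bond percolation measure $P$ on $\Z^2$ that is invariant under the lattice symmetries, and every $n\ge1$, we have $P(\mathcal C(4n,n))\ge\psi(P(\mathcal C(n,4n)))$.
\end{thm}

The next statement collects Theorems 1--3 and the construction in Section 3 of \cite{ALS}. Set $\gamma=\sqrt{\pi/2}$.

\begin{thm}[Excursion decomposition \cite{ALS}]\label{thm:ALS}
Let $\Phi$ be the zero boundary GFF in a square $D$ centred at the origin.
\begin{enumerate}
\item Almost surely $\Phi=\sum_k\sigma_k\nu_k$ in $H^{-2}(D)$. The $\nu_k$ are positive measures whose supports $C_k$ are disjoint and connected, with diameters decreasing to $0$. The decomposition is a measurable function of $\Phi$. Given $(C_k,\nu_k)_k$, the signs $\sigma_k$ are independent and uniform.
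\item Let $C_*$ be the outermost cluster whose outer boundary surrounds the origin. Let $\sigma_*$ be its sign and $O_*$ the interior of its outer boundary. Then $\partial O_*$ is a CLE$_4$ loop. Given $O_*$, $\sigma_*$ and the field outside $O_*$, the restriction of $\sigma_*\Phi$ to $O_*$ has the law of $\gamma+\Phi^{O_*}$.
\item If metric graph GFFs converge almost surely to $\Phi$ in $H^{-\eps}$, then for each $k$ the $k$-th largest sign cluster converges in probability to $C_k$ in the Hausdorff distance, together with its sign and its measure.
\end{enumerate}
\end{thm}

The domain $O_*$ is admissible, since the CLE$_4$ carpet has Minkowski dimension less than $2$ \cite{ASW}. As $\av{\cdot}_{D,0}$ is equivalent to the law of the GFF, the decomposition is also defined under this measure.

\begin{lemma}[Excursion decomposition of $\varphi^4_2$]\label{lem:exc}
Under $\av{\cdot}_{D,0}$ the following hold.
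\begin{enumerate}
\item Given $(C_k,\nu_k)_k$, the signs are independent and uniform. Moreover $\av{\Phi(f)\Phi(g)}_{D,0}>0$ for all non-zero smooth $f,g\ge0$ supported in $D$.
\item Given $O_*$, the restriction of $\sigma_*\Phi$ to $O_*$ has law $\av{\cdot}_{O_*,\gamma}$.
\item The clusters under $\P_{D_a}$, ordered by diameter, converge jointly in law to $(C_k)_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Couple the metric graph GFFs so that both the field and $U_a$ converge almost surely. The densities $e^{-U_a}/\E e^{-U_a}$ then converge in $L^1$, and (3) follows from Theorem \ref{thm:ALS}(3). On the metric graph, the signs are independent of the clusters, their measures and $U_a$ taken together. This passes to the limit and gives the first part of (1). Thus $\av{\Phi(f)\Phi(g)}_{D,0}$ is the expectation of $\sum_k\nu_k(f)\nu_k(g)$. This non-negative variable has positive mean under the GFF, and hence under any equivalent law.

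For (2), recall that the Wick powers are local functions of $\Phi$ and belong almost surely to $H^{-s}$ for every $s>0$. Since $\partial O_*$ has Minkowski dimension less than $2$, for small $s$ the indicator of $O_*$ is a limit in $H^s$ of smooth functions supported in $O_*$. The same is true for $D\setminus\overline{O_*}$. Hence $U_D$ is the sum of $U_{O_*}$, evaluated at $\sigma_*\Phi$, and of a function of $O_*$ and the field outside it. Now apply Theorem \ref{thm:ALS}(2).
\end{proof}

\section{Constant boundary values and the plus phase}\label{s:bc}

In this section $\mu$ is fixed, and we write $M(h)$ and $m^*$ for $M(\mu,h)$ and $m^*(\mu)$. Let $m^{O,b,h}$ be the magnetization of the system on $O_a$ with $\kappa=0$ and $H=be+a^2h$. Theorem \ref{thm:bc} rests on two propositions. The first compares nested domains, with constants that do not depend on their shapes.

\begin{prop}\label{prop:dom}
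There are constants $b_1\ge1$ and $C_1$ with the following property. For every admissible $O$ and all small enough $a$,
$$m_x^{O,b,h}\le m_x^{O',C_1b,h}$$
for all admissible $O'\subset O$, $x\in O'_a$, $b\ge b_1$ and $h\in[0,1]$.
\end{prop}

The second says that in a square with an external field, the boundary has an effect of surface order.

\begin{prop}\label{prop:square}
For integers $n\ge1$, $b\ge0$ and $h\in(0,1]$,
$$\av{\Phi(\Lambda_n)}_{\Lambda_n,b,h}\le\av{\Phi(\Lambda_n)}_{\Lambda_n,0,h}+Cbn/h.$$
\end{prop}

To prove Proposition \ref{prop:dom}, we gradually pin the field outside $O'$ to a constant. By (C2), pinning a spin to a value above its mean increases the magnetization everywhere. The work lies in bounding these means along the way.

\subsection{Pinning one scale at a time}

Let $W=O_a$ and $\Gamma=a\Z^2\setminus O'_a$. We define measures $\eta_i$ on $\Gamma$ for $i\ge0$. For $i<J$, put $\rho=2^{-i}$ and choose a maximal $\rho$-separated subset of $\Gamma$. Since $\Gamma$ is connected and unbounded, within distance $\rho$ of each chosen point there are $\rho/a$ vertices of $\Gamma$ lying in distinct rows, or else in distinct columns. Give each of them mass $a/\rho$, and let $\eta_i$ be the sum of these unit masses. For $i\ge J$, let $\eta_i=2^{i-J}\1_\Gamma$. In both cases
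$$\eta_i(\Lambda_u(z))\le C(2^iu+4^iu^2)\qquad(u\ge a).$$
For $t\in\R$, set
$$\kappa^t=\sum_{i\ge0}\min(1,8^{t-i})\,\eta_i,$$
and let $\kappa^{-\infty}=0$. As $t$ increases, $\kappa^t$ goes from $0$ to $+\infty$ on $\Gamma$, and
\begin{equation}\label{eq:kappa}
0\le\partial_t\kappa^t\le(\log8)\kappa^t,\qquad \kappa^t(\Lambda_u(z))\le C2^tu\quad\text{for }a\le u\le\min(1,2^{-t}).
\end{equation}

For $\theta\ge1$, let $G$ be the inverse of $-\Delta+a^2\theta+\kappa^t$ on $W$, with zero boundary conditions. It is the Green's function of the continuous-time random walk killed at rate $a^2\theta+\kappa^t$ and on leaving $W$. Note that $G(e+\kappa^t+a^2\theta)=1$. Define
$$L(x)=a^2\sum_zG(x,z)\le\frac1\theta,\qquad\delta(z)=c_a-G(z,z)\ge0,\qquad\K(x)=a^2\sum_zG(x,z)(1+\delta(z)).$$
The function $\delta$ measures the negative mass that Wick ordering creates near the pinned set. It is controlled by the local scale
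$$\varrho(z)=\min\big\{1,\ \dist(z,a\Z^2\setminus W),\ \max(\dist(z,\Gamma),2^{-t},a)\big\}.$$

\begin{lemma}\label{lem:rw}
There are absolute constants $C$ and $\alpha\in(0,1)$ such that:
\begin{enumerate}
\item $\delta(z)\le C(1+\log\theta+\log(1/\varrho(z)))$;
\item $\K(x)\le C(1+\log\theta)\sqrt{L(x)}$;
\item $L(x)\le C2^{-2\alpha t}$ for $x\in\Gamma\cap W$ and $t\ge0$;
\item $G\kappa^t\le C8^t$ for $t\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=\frac12\min(\varrho(z),\theta^{-1/2})$. If $u\le4a$, then (1) follows from $\delta\le c_a$. Otherwise let $G_B$ be the massless Green's function of $B=\Lambda_u(z)$. The resolvent identity gives
$$G(z,z)\ge G_B(z,z)-\sum_wG_B(z,w)^2(a^2\theta+\kappa^t_w).$$
Either $B$ misses $\Gamma$, or $u\le2^{-t}$. Since $G_B(z,w)\le C+C\log\frac{u}{|z-w|+a}$, in both cases \eqref{eq:kappa} shows that the sum is bounded. As $G_B(z,z)\ge c_a-C(1+\log(1/u))$, we obtain (1).

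For (2) and (3) we need a killing estimate. Let $x\in\Gamma$, $0\le i\le\min(t,J)$ and $\rho=2^{-i}$. We claim that from any point of $\Lambda_{4\rho}(x)$, the walk is killed before leaving $\Lambda_{8\rho}(x)$ with probability at least $c$. Indeed, $\kappa^t$ dominates a unit mass $\eta$ within distance $2\rho$ of $x$ such that $\eta(\Lambda_u(z))\le Cu/\rho$ for $u\ge a$. Integrate $\eta$ along the unkilled walk until it leaves $\Lambda_{8\rho}(x)$. The mean of this integral is at least $c$, because the Green's function of the box is bounded below on $\Lambda_{4\rho}(x)$. From any starting point the mean is at most $C$, because the singularity is logarithmic. By the Markov property the second moment is bounded, and the claim follows from the Paley--Zygmund inequality. If $x\notin W$, the claim holds for all $i\le J$, since the complement of $W$ also carries such a unit mass and the walk dies there.

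Let $1\le k\le J$. From any point of $\{\varrho\le2^{-k}\}$, the walk is thus killed within distance $C2^{-k}$ with probability at least $c$. By the strong Markov property, $a^2\sum_zG(x,z)\1_{\varrho(z)\le2^{-k}}\le C4^{-k}$. With (1), this gives
$$\K(x)\le C(1+\log\theta)L(x)+C\sum_{k\ge1}\min(L(x),4^{-k}),$$
which proves (2).

For (3), suppose first that $t\le J$ and start the walk within distance $a$ of $x\in\Gamma$. Apply the claim at every second dyadic scale between $2^{-t}$ and $2^{-t/2}$. It shows that the walk leaves $\Lambda_{8\cdot2^{-t/2}}(x)$ alive with probability at most $C2^{-2\alpha t}$, for some $\alpha\le1/2$. The time before this exit contributes at most $C2^{-t}$ to $L$, and $L\le1$ everywhere. So $L\le C2^{-2\alpha t}$ within distance $a$ of $\Gamma$. If $t>J$, the killing rate on $\Gamma$ is at least $2^{t-J-1}$, and conditioning on the first jump gives $L(x)\le C2^{J-t}2^{-2\alpha J}$.

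Finally, for $t\le0$ we have $\kappa^t=8^t\kappa^0$. Then (4) follows from \eqref{eq:kappa} and the bound $G\le(a^2-\Delta)^{-1}$, whose kernel has a logarithmic singularity and decays exponentially.
\end{proof}

With a large auxiliary mass, the linear response of the interacting system is close to the Gaussian one.

\begin{lemma}\label{lem:linear}
There are constants $\theta$ and $C_2$ such that the following holds for small $a$, uniformly in $O$, $O'$ and $t$. We have $C_2\K\le1$, and the system on $W$ with masses $a^2\theta+\kappa^t$ satisfies
$$SF(x)\le GF(x)+C_2\K(x)\|GF\|_\infty\qquad\text{for all }F\ge0.$$
\end{lemma}

\begin{proof}
Take $\theta$ large enough for (C5). Integration by parts gives
$$S(x,y)=G(x,y)-a^2\sum_zG(x,z)\av{V'(\varphi_z)\varphi_y},$$
where
$$\av{V'(\varphi_z)\varphi_y}=\big(\mu+3\lambda(S(z,z)-c_a)\big)S(z,y)+\lambda u_4(z,z,z,y).$$
By (C3) and (C5), the last expression is at most $|\mu|S(z,y)$. Taking $x=y$ and using Cauchy--Schwarz, we find $S(z,z)\ge G(z,z)-C$, that is, $c_a-S(z,z)\le\delta(z)+C$. The lower bound in (C3) now yields
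$$-\sum_y\av{V'(\varphi_z)\varphi_y}F_y\le C(1+\delta(z))SF(z)+6\lambda^2a^2\sum_wS(z,w)^3SF(w).$$
Therefore $SF\le GF+C'\K\|SF\|_\infty$, with $C'$ independent of $\theta$. By Lemma \ref{lem:rw}(2) and $L\le1/\theta$, we can choose $\theta$ so that $C'\K\le1/2$. Then $\|SF\|_\infty\le2\|GF\|_\infty$, and the lemma holds with $C_2=2C'$.
\end{proof}

From now on $\theta$ is fixed. We next remove the auxiliary mass, using the sublinearity of $M$. This is where $\lambda>0$ is needed.

\begin{lemma}\label{lem:apriori}
There are constants $b_1\ge1$, $t_1>0$ and $C$ such that, for each $O$ and all small enough $a$, the following holds. Let $b\ge b_1$, $0\le b'\le b$, $h\in[0,1]$ and $F=b'e+b\kappa^t$. Then the system on $W$ with masses $\kappa^t$ and field $F+a^2h$ satisfies
$$m_x\le GF(x)+Cb\,\K(x).$$
If moreover $b'\le b/4$ and $t\le-t_1$, then $m_x\le b$ for all $x$.
\end{lemma}

\begin{proof}
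For $B>0$ and $s\in[0,\theta]$, let $m(s)$ be the magnetization after adding $a^2s$ to the masses and $a^2sB$ to the field. By (C2),
$$\partial_sm_z(s)\ge a^2\sum_x(B-m_x(s))\av{\varphi_z;\varphi_x}.$$
Suppose that $\max m(\theta)<B$, and decrease $s$ starting from $\theta$. As long as $\max m(s)<B$, all the magnetizations decrease, so this inequality persists down to $s=0$. Thus
\begin{equation}\label{eq:pin}
\max m(\theta)<B\quad\Longrightarrow\quad m=m(0)\le m(\theta).
\end{equation}

By Lemma \ref{lem:thermo}(2), we can choose $b_1\ge1$ with $M(\mu+\theta,2\theta b_1)\le b_1/16$. By Lemma \ref{lem:thermo}(1), for small $a$ the system on $W$ with masses $a^2\theta$ and field $2a^2\theta B$ has magnetization at most $B/8$ when $B=b_1$. By concavity this extends to all $B\ge b_1$. Since $\theta B+h\le2\theta B$, (C1) and (C2) give two bounds for such $B$:
$$m(\theta)\le B/8+SF,\qquad m(\theta)\le2\theta B\,S(a^2\1)+SF.$$
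Here $S$ is as in Lemma \ref{lem:linear}.

As $GF\le b$, that lemma gives $SF\le GF+C_2b\K\le2b$. It also gives $S(a^2\1)\le L+C_2\K\le(1+C_2)\K$. Take $B=4b$. The first bound shows that \eqref{eq:pin} applies, and the second then gives the main claim.

If $b'\le b/4$ and $t_1$ is large, then $GF\le3b/8$ for $t\le-t_1$, by Lemma \ref{lem:rw}(4). So $SF\le3b/4$, and \eqref{eq:pin} applies with $B=b$.
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{prop:dom}]
Consider the system on $W$ with masses $\kappa^t$ and field $be+\beta(t)\kappa^t+a^2h$, for a non-decreasing function $\beta$ equal to $4b$ on $(-\infty,-t_1]$. By Lemmas \ref{lem:apriori} and \ref{lem:rw}, for $x\in\Gamma\cap W$,
$$m_x\le\beta(t)\quad\text{if }t\le-t_1,\qquad m_x\le\beta(t)(1+C2^{-\alpha t})\quad\text{if }t>-t_1,$$
with $C$ independent of $\beta$. For $t>-t_1$, define $\beta$ by $\partial_t\beta=C(\log8)2^{-\alpha t}\beta$. Then $\beta(+\infty)=C_1b$ for a finite constant $C_1$. By (C2) and \eqref{eq:kappa},
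$$\partial_tm_z\ge\sum_{x\in\Gamma\cap W}\Big((\beta-m_x)\,\partial_t\kappa^t_x+(\partial_t\beta)\,\kappa^t_x\Big)\av{\varphi_z;\varphi_x}\ge0.$$
As $t\to-\infty$, $m_z$ tends to $m_z^{O,b,h}$. As $t\to+\infty$, the field on $\Gamma\cap W$ is pinned to $C_1b$. The boundary values on $O'_a$ are then $C_1b$ or $b\le C_1b$, so by (C1) the limit of $m_z$ is at most $m_z^{O',C_1b,h}$ for $z\in O'_a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Let $O=\Lambda_n$ and $m=m^{O,0,h}$. By concavity, first in $b$ and then in $h$,
$$\av{\Phi_a(\Lambda_n)}_{\Lambda_n,b,h}-\av{\Phi_a(\Lambda_n)}_{\Lambda_n,0,h}\le b\sum_xe_x\,\partial_hm_x\le\frac bh\sum_xe_xm_x.$$
Lemma \ref{lem:apriori}, with $t=-\infty$, $b'=0$ and $b_1$ in place of $b$, gives $m\le C\K$. Now $\sum_xe_xG(x,z)$ is the probability that the walk from $z$ leaves $W$ before being killed. It is at most $Ce^{-cd(z)}$, where $d(z)=\dist(z,\partial\Lambda_n)$. By Lemma \ref{lem:rw}(1),
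$$\sum_xe_xm_x\le Ca^2\sum_{z\in W}e^{-cd(z)}\big(1+\log_+(1/d(z))\big)\le Cn.$$
It remains to let $a\to0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thm:bc}}

\begin{proof}[Proof of Theorem \ref{thm:bc}]
Put $b_2=C_1b_1$. Apply Proposition \ref{prop:dom} to the pair $O\subset\Lambda_N$, use (C1) and let $a\to0$. For a density $f$ vanishing outside $O$ and $b\ge b_2$, this gives $\av{\Phi(f)}_{O,b,h}\ge\av{\Phi(f)}_{\Lambda_N,0,h}$. Letting $N\to\infty$ and then $h\to0$,
\begin{equation}\label{eq:lower}
\av{\Phi(f)}_{O,b}\ge m^*\qquad(b\ge b_2).
\end{equation}

For the upper bound, suppose that $\dist(\supp f,O^c)>2n$ and that $b\ge b_1$. For lattice points $x\in\supp f$ and $y\in\Lambda_n$, the square $\Lambda_n(x-y)$ lies in $O$. Hence $m_x^{O,b,h}\le m_y^{\Lambda_n,C_1b,h}$. Average over $y$, let $a\to0$, and use Proposition \ref{prop:square} and Lemma \ref{lem:thermo}(1). Since the magnetization increases with $b$, we get
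\begin{equation}\label{eq:upper}
\av{\Phi(f)}_{O,b,h}\le M(h)+\frac{C(1+b)}{hn}\qquad(b\ge0,\ 0<h\le1).
\end{equation}
The left side increases with $h$, so \eqref{eq:lower} and \eqref{eq:upper} prove the theorem for $b\ge b_2$.

Now let $b_0>0$ be arbitrary, and take any sequence $(O_k,f_k)$ with $\dist(\supp f_k,O_k^c)\to\infty$. Let $F_k(b)$ be the lattice approximation of $\av{\Phi(f_k)}_{O_k,b}$. Choose its mesh so small that the error tends to $0$ at $b_0$ and at each rational $b\ge b_2$. By (C4), the $F_k$ are holomorphic on $\{\Re b>0\}$ with non-negative real part. They converge to $m^*$ at every rational $b\ge b_2$. They therefore form a normal family whose only limit point is the constant $m^*$, and in particular $F_k(b_0)\to m^*$.
\end{proof}

We record the two consequences needed in the next section. Let $X_n=\Phi(\Lambda_n)/|\Lambda_n|$.

\begin{cor}\label{cor:use}
The following hold.
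\begin{enumerate}
\item $\eps_n:=\sup\av{|X_n-m^*|}_{O,\gamma}\to0$ as $n\to\infty$, where the supremum is over admissible $O\supset\Lambda_{2n}$.
\item If $m^*>0$, then $v_\mu(n)\ge cn^3$ for all large integers $n$.
\end{enumerate}
\end{cor}

\begin{proof}
By convexity, (C1) and \eqref{eq:upper}, for $h\in(0,1]$ and large $n$,
$$\log\av{e^{h|\Lambda_n|X_n}}_{O,\gamma}\le h|\Lambda_n|\av{X_n}_{O,\gamma,h}\le h|\Lambda_n|\big(M(h)+C/(hn)\big).$$
Hence $\av{(X_n-M(h)-C/(hn))_+}_{O,\gamma}\le1/(h|\Lambda_n|)$. Letting $n\to\infty$ and then $h\to0$, we see that $\av{(X_n-m^*)_+}_{O,\gamma}\to0$ uniformly in $O$. Also $\av{X_n}_{O,\gamma}\to m^*$ uniformly, by Theorem \ref{thm:bc}. This proves (1).

For (2), combine \eqref{eq:lower}, Proposition \ref{prop:square} and (C2) to get
$$m^*\le\av{X_n}_{\Lambda_n,b_2,h}\le\av{X_n}_{\Lambda_n,0,h}+\frac C{hn}\le\frac{h\,v_\mu(n)}{|\Lambda_n|}+\frac C{hn}.$$
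Then take $h=2C/(m^*n)$.
\end{proof}

\section{Percolation of the excursion clusters}\label{s:perco}

Until the last subsection we assume that $m^*=m^*(\mu)>0$. All scales and ratios of scales are powers of $2$. We write $\P_N$ for the lattice measure on $\Lambda_N$, and $A\lr A'$ if an open path joins $A$ to $A'$. Let $A_r=\Lambda_{2r}\setminus\overline{\Lambda_r}$, and let $p_a(r)$ be the probability, under the measure $\P_{A_r\cap a\Z^2}$, that an open circuit surrounds the origin. This measure has zero boundary values on both sides of the annulus.

The proof of Theorem \ref{thm:order} is divided into three propositions. First, along a sequence of scales, circuits occur with positive probability despite these boundary values.

\begin{prop}\label{prop:scales}
There are $K_0\ge2$ and an infinite set $\mathcal N$ of scales such that, for every $K\ge K_0$,
$$\inf_{n\in\mathcal N}\liminf_{a\to0}p_a(Kn)>0.$$
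\end{prop}

Next, the excursion decomposition turns this into a statement with high probability.

\begin{prop}\label{prop:arm}
For every $K\ge K_0$,
$$\lim_{n\in\mathcal N,\,n\to\infty}\ \liminf_{a\to0}\P_{2Kn}(\Lambda_n\lr\partial\Lambda_{Kn})=1.$$
\end{prop}

Finally we obtain a finite-size criterion. For $r\ge8n$, let $E_{n,r}$ be the following increasing event. The boxes $\Lambda_n$ and $\Lambda_n((2r,0))$ are joined by an open path in $\Lambda_{4r}$, and for $z=0$ and $z=(2r,0)$ an open circuit in $\Lambda_{r/4}(z)$ surrounds $\Lambda_n(z)$.

\begin{prop}\label{prop:crit}
For every $\eps>0$ there are $n$ and $r\ge8n$ with $\liminf_{a\to0}\P_{4r}(E_{n,r})\ge1-\eps$.
\end{prop}

\subsection{An RSW estimate with zero boundary values}

\begin{lemma}\label{lem:rsw}
For all $c_1>0$ and $K_1\ge4$ there is $K_2\ge2$ with the following property. For each $K\ge K_2$ there is $c_2=c_2(c_1,K_1,K)>0$ such that, for all $n\ge1$ and small $a$,
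$$\P_{K_1n}(\Lambda_n\lr\partial\Lambda_{2n})\ge c_1\quad\Longrightarrow\quad p_a(Kn)\ge c_2.$$
\end{lemma}

\begin{proof}
We build an invariant measure to which Theorem \ref{thm:KST} applies. Delete each horizontal and each vertical line of $a\Z^2$ independently with probability $a/n$. In each remaining rectangle $W$, sample $\P_W$ independently. The resulting percolation measure $P$ is invariant under the lattice symmetries. It is also positively associated. Indeed, it is so given the lines, by (F1), and the conditional law is monotone in the lines, by (F2), so Harris' inequality applies.

With probability bounded below in terms of $K_1$, no deleted line meets $\Lambda_{K_1n}$. So by (F2), $P(\Lambda_n\lr\partial\Lambda_{2n})$ is bounded below. Such a path crosses one of four $n\times4n$ rectangles in the short direction. By Theorem \ref{thm:KST}, the rectangle $Q=[-2n,2n]\times[-n/2,n/2]$ is crossed horizontally with $P$-probability at least some $c'=c'(c_1,K_1)>0$.

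Choose $K'$ so large that, with probability at least $1-c'/2$, deleted lines enclose $Q$ in a rectangle contained in $\Lambda_{K'n}$. Then (F2) shows that $Q$ is crossed horizontally with $\P_{K'n}$-probability at least $c'/2$. For $K\ge8K'$, a circuit in $A_{Kn}$ can be formed from at most $CK$ translates and rotations of this event, whose boxes $\Lambda_{K'n}(z)$ all lie in $A_{Kn}$. We conclude by (F1) and (F2).
\end{proof}

\subsection{Proofs of the propositions}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
We find scales at which large clusters carry half of the variance of the field.

First we bound the contribution of small clusters. Let $B$ be a square, and under $\P_N$ condition on the clusters that meet $B^c$. The rest of the configuration lives on some $W\subset B$. Its law is $\P_W$ reweighted by the factors $e^{-|\varphi_x\varphi_y|}$ of the closed edges leading to the explored clusters. These factors are decreasing, so by (F1) and (F2) this law is dominated by the zero boundary measure in $B$. Hence, by \eqref{eq:moments}, the expected sum of the squared masses of the clusters contained in $B$ is at most $\av{\Phi_a(B)^2}_{B,0}$.

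Let $u(N)=v_\mu(N)/N^2$. A cluster of diameter at most $m$ lies in $\Lambda_{2m}(z)$ for some $z\in m\Z^2$. Therefore, for $1\le m\le N$,
$$\limsup_{a\to0}\E_N\sum_{k:\,\mathrm{diam}\le m}\nu^a_k(\Lambda_N)^2\le C_3N^2u(2m),$$
with $C_3$ an absolute constant. Fix a power of two $A\ge2$ with $\sqrt A\ge2C_3$. By Corollary \ref{cor:use}(2), $u(N)\ge cN$. So there are infinitely many powers $N$ of $A$ with $u(N)\ge\sqrt A\,u(N/A)$. For such $N$ and $m=N/(2A)$, the bound above is at most $v_\mu(N)/2$.

Let $Z$ be the sum of $\nu^a_k(\Lambda_N)^2$ over the clusters of diameter larger than $m$. By \eqref{eq:moments}, as $a\to0$ we have $\E_NZ\ge v_\mu(N)/2-o(1)$ and $\E_NZ^2\le3v_\mu(N)^2+o(1)$. Thus $\P_N(Z>0)\ge1/13$ for small $a$.

Put $n=m/8$. A cluster of diameter larger than $m$ joins $\Lambda_n(z)$ to $\partial\Lambda_{2n}(z)$ for one of at most $CA^2$ points $z\in n\Z^2$. By (F2), it follows that $\P_{64An}(\Lambda_n\lr\partial\Lambda_{2n})\ge c/A^2$. Let $\mathcal N$ be the set of these $n$, and apply Lemma \ref{lem:rsw}.
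\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arm}]
Let $r=Kn$. The event that $\Lambda_n$ is not joined to $\partial\Lambda_r$ depends only on the edges in $\overline{\Lambda_r}$. By (F2), given this event there is an open circuit around the origin in $A_r$ with probability at least $p_a(r)$. The cluster of such a circuit cannot meet $\Lambda_n$. Thus
\begin{equation}\label{eq:ratio}
p_a(r)\,\P_{2r}(\Lambda_n\not\lr\partial\Lambda_r)\le\P_{2r}(\text{some cluster avoids $\Lambda_n$ and has a circuit around $\Lambda_r$}).
\end{equation}

We let $a\to0$ on the right, using Lemma \ref{lem:exc}(3) in $D=\Lambda_{2r}$. Only finitely many of the clusters $C_k$ have diameter at least $r$. Avoiding the open set $\Lambda_n$ is preserved by Hausdorff limits, and so is separating $\Lambda_r$ from infinity. So in the limit we obtain a cluster $C_k$ that avoids $\Lambda_n$ and whose outer boundary surrounds $\Lambda_r$. Either $C_k=C_*$, or $C_*$ lies outside the outer boundary of $C_k$ and surrounds it. In both cases the event
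$$\mathcal H=\{O_*\supset\Lambda_r,\ C_*\cap\Lambda_n=\emptyset\}$$
occurs. The upper limit of the right side of \eqref{eq:ratio} is therefore at most $\av{\1_{\mathcal H}}_{D,0}$.

The event $\mathcal H$ depends only on the clusters, and on it $C_*$ does not contribute to $\Phi$ in $\Lambda_n$. By Lemma \ref{lem:exc}(1), $\av{\sigma_*X_n\1_{\mathcal H}}_{D,0}=0$. Using Lemma \ref{lem:exc}(2) and Corollary \ref{cor:use}(1),
$$m^*\av{\1_{\mathcal H}}_{D,0}=\av{(m^*-\sigma_*X_n)\1_{\mathcal H}}_{D,0}\le\av{|m^*-\sigma_*X_n|\,\1_{O_*\supset\Lambda_r}}_{D,0}\le\eps_n.$$
Since $\eps_n\to0$, the result follows from \eqref{eq:ratio} and Proposition \ref{prop:scales}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crit}]
We first make the bound of Proposition \ref{prop:scales} uniform in $K$. Fix $K\ge K_0$ and let $n'=Kn/2$. By Proposition \ref{prop:arm}, $\P_{4n'}(\Lambda_{n'}\lr\partial\Lambda_{2n'})\ge1/2$ for large $n\in\mathcal N$ and small $a$. Apply Lemma \ref{lem:rsw} at scale $n'$, with $c_1=1/2$ and $K_1=4$. We obtain constants $K_3\ge K_0$ and $c_3>0$ such that, for each $K\ge K_3$,
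$$p_a(Kn)\ge c_3\qquad\text{for large $n\in\mathcal N$ and small $a$}.$$

Choose $j\ge1$ with $(1-c_3)^j\le\eps/6$, and put $K=2^{j+2}K_3$ and $r=Kn$. The $j$ annuli $A_{2^iK_3n}$, $0\le i<j$, are disjoint and lie in $\Lambda_{r/4}$. Let $z$ be any lattice point with $\Lambda_{r/4}(z)\subset\Lambda_{4r}$. By (F2), with $\P_{4r}$-probability at least $1-\eps/6$, an open circuit in $\Lambda_{r/4}(z)$ surrounds $\Lambda_n(z)$.

Next, $\partial\Lambda_r$ is covered by the $8K$ boxes $\Lambda_n(y)$ with $y\in\partial\Lambda_r\cap n\Z^2$. By (F1), for one of them,
$$\P_{2r}\big(\Lambda_n\text{ is not joined to }\Lambda_n(y)\text{ in }\overline{\Lambda_r}\big)\le\P_{2r}(\Lambda_n\not\lr\partial\Lambda_r)^{1/(8K)}.$$
As $K$ is fixed, Proposition \ref{prop:arm} makes this at most $\eps/6$ for large $n\in\mathcal N$ and small $a$. By symmetry we may take $y$ on the right side of $\Lambda_r$. Reflecting in that side, the same bound holds for a path from $\Lambda_n((2r,0))$ to $\Lambda_n(y)$, under the measure on $\Lambda_{2r}((2r,0))$. By (F2), both bounds hold under $\P_{4r}$.

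The two paths go from $\Lambda_n(y)$ to the outside of $\Lambda_{r/4}(y)$, so a circuit around $\Lambda_n(y)$ in $\Lambda_{r/4}(y)$ joins them. Together with the circuits around $0$ and $(2r,0)$, these five events imply $E_{n,r}$.
\end{proof}

\subsection{Conclusion of the proofs of Theorems \ref{thm:order} and \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:order}]
Suppose that $m^*(\mu)>0$. Let $\eps$ be a small absolute constant, chosen below, and take $n,r$ from Proposition \ref{prop:crit}. Changing $\mu$ to $\mu'$ reweights $\P_{4r}$ by $\exp(\frac{\mu-\mu'}2a^2\sum_x(\varphi_x^2-c_a))$. The sum $a^2\sum_x(\varphi_x^2-c_a)$ has exponential moments that are bounded uniformly in $a$. So for $\mu'$ close to $\mu$ and small $a$, we still have $\P_{4r}(E_{n,r})\ge1-3\eps$. From now on we work at such a $\mu'$, and constants may depend on $n$, $r$ and $\mu'$.

Consider $\P_N$ for large $N$. Call an edge of $2r\Z^2\cap\Lambda_{3N/4}$ good if the corresponding translate or rotation of $E_{n,r}$ occurs. Any $k$ such edges include at least $k/C_4$ whose boxes $\Lambda_{4r}(\cdot)$ are disjoint, with $C_4$ an absolute constant. By (F2), they are all bad with probability at most $(3\eps)^{k/C_4}$. If $\eps$ is small, Peierls' argument shows that any two points $z,z'\in2r\Z^2\cap\Lambda_{N/2}$ are joined by good edges with probability at least $1/2$.

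Set
$$Y_z=a^2\sum_{x\in\Lambda_n(z)}|\varphi_x|\1_{x\lr\partial\Lambda_{r/4}(z)}.$$
If $z\neq z'$ are joined by good edges, then the circuits glue the successive paths together, and all the vertices counted in $Y_z$ and $Y_{z'}$ belong to one cluster. By \eqref{eq:moments}, (F1) and (F2),
\begin{equation}\label{eq:lro}
\av{\Phi_a(\Lambda_N)^2}_{\Lambda_N,0}\ge\frac12\sum_{z\ne z'}\E_N[Y_z]\,\E_N[Y_{z'}]\ge cN^4\,\E_r[Y_0]^2.
\end{equation}

It remains to bound $\E_r[Y_0]$ from below. Let $A'=\Lambda_r\setminus\overline{\Lambda_{r/4}}$, and under $\P_r$ put
$$Q=\sum_k\nu^a_k(\Lambda_n)\nu^a_k(A'),\qquad Z=\sum_k\nu^a_k(A')^2.$$
Then $Q\le Y_0\sqrt Z$. By \eqref{eq:moments}, $\E_rQ^2$ and $\E_rZ$ stay bounded as $a\to0$. Moreover, $\E_rQ$ has a positive limit, by (C1) and Lemma \ref{lem:exc}(1). The Paley--Zygmund and Markov inequalities give $\P_r(Q\ge c,\,Z\le C)\ge c$, so $\E_r[Y_0]$ is bounded below. Letting $a\to0$ in \eqref{eq:lro} proves the first claim for dyadic $N$. It extends to all $N$ because $v_{\mu'}$ is increasing.

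For the converse, note that $\Phi(\Lambda_N)$ is symmetric under $\av{\cdot}_{\Lambda_N,0}$, with fourth moment at most $3v_\mu(N)^2$. By the Paley--Zygmund inequality, it exceeds $\frac12\sqrt{v_\mu(N)}$ with probability at least $1/12$. By convexity and Lemma \ref{lem:thermo}(1),
$$h|\Lambda_N|M(\mu,h)\ge\log\av{e^{h\Phi(\Lambda_N)}}_{\Lambda_N,0}\ge\frac h2\sqrt{v_\mu(N)}-\log12.$$
Hence $M(\mu,h)\ge\frac18\limsup_N\sqrt{v_\mu(N)}/N^2$ for every $h>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:order}, the set $\{\mu:m^*(\mu)>0\}$ is open. It therefore does not contain its supremum $\mu_c$. By Lemma \ref{lem:thermo}(3), $\limsup_{\mu\uparrow\mu_c}m^*(\mu)\le m^*(\mu_c)=0$.
\end{proof}

\section{Further comments and open questions}\label{s:further}

At $\mu=\mu_c$, our three theorems show that no constant boundary value produces magnetization in the bulk, and that $v_{\mu_c}(N)=o(N^4)$. The same holds for all $\mu\ge\mu_c$. It holds in particular at the point where the mass gap of the symmetric phase closes, which is the critical point of \cite{GJ74,MR}. We do not address here whether the two critical points coincide.

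The argument gives no rate of decay for $m^*$, since Section \ref{s:perco} works along a sequence of scales and under the assumption $m^*>0$. The model is expected to belong to the Ising universality class, with $m^*(\mu)$ of order $(\mu_c-\mu)^{1/8}$. In terms of the excursion decomposition, this suggests that the critical cluster boundaries, which look like CLE$_4$ loops at small scales, should converge to CLE$_{16/3}$ at large scales. A first step would be to prove crossing estimates at $\mu_c$ at all large scales.

\end{document}
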